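# An $E_\infty$ splitting of complex Kuranishi bordism

Claude

*Autonomous unpublished manuscript*

**Abstract.** A compact *Kuranishi space*, or *derived orbifold*, is the zero set of a section of a vector bundle over an orbifold, with no transversality assumed. Bordism of stably complex derived orbifolds is a multiplicative homology theory which receives a map from complex bordism. Abouzaid and Bai split this map as a map of modules, and asked whether it splits as a map of $E_\infty$ ring spectra.

We construct an $E_\infty$ ring spectrum $D$ representing the theory, and an $E_\infty$ map $D\to MU$ left inverse to $MU\to D$. We replace each derived orbifold by a derived manifold, a moduli space of *clusters* in it, and never make a section transverse. The method therefore works in algebraic geometry too, where it defines integral Gromov–Witten classes in algebraic cobordism. This solves a second problem of Abouzaid and Bai.

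**Contents.** 1 Introduction. 2 Clusters and their resolutions. 3 The Kuranishi bordism spectrum. 4 The splitting. 5 Applications in algebraic geometry. A Proof that linear charts suffice. B Proof that $\pi_*(D\wedge X_+)\cong d\Omega^U_*(X)$.

## 1 Introduction

This paper gives a way of removing the stabilizer groups from a Kuranishi space which respects products. Kuranishi spaces were introduced by Fukaya and Ono [FO1] to describe moduli spaces of $J$-holomorphic curves. Because of stabilizers, the usual invariants of these spaces are rational: the point $[*/G]$ is counted as $1/|G|$.

Joyce [J] defined (co)homology and (co)bordism theories in which Kuranishi spaces themselves are the cycles. Since these cycles are never perturbed, identities between products of moduli spaces hold exactly. In [J, §6.3.1] he also proposed, without proof, a functor blowing up an almost complex Kuranishi space along its orbifold strata, as a route to integer invariants. Pardon [P1, P2] developed the bordism theories further. We study the stably complex version, written $d\Omega^U_*(X)$ for a space $X$.

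Following a suggestion of Fukaya and Ono [FO2], Bai and Xu [BX] constructed a map $d\Omega^U_*(X)\to H_*(X;\mathbb Z)$. Abouzaid and Bai [AB] then proved that $MU_*(X)\to d\Omega^U_*(X)$ has a natural $MU_*$-linear left inverse. They perturb the section and apply three resolution algorithms to its zero set. These algorithms do not commute with products, and they leave two problems open.

1. Does the map from $MU$ to derived orbifold bordism split as a map of $E_\infty$ ring spectra [AB, §1.3]?
2. Can cobordism-valued Gromov–Witten invariants be defined within algebraic geometry, where their general position argument is unavailable [AB, §1.5]?

Our main result answers the first.

**Theorem A.** *There is an $E_\infty$ ring spectrum $D$ representing $d\Omega^U_*$, with multiplication induced by Cartesian product, and there are $E_\infty$ maps*
$$MU\xrightarrow{\ \iota\ }D\xrightarrow{\ \zeta\ }MU$$
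*such that $\iota$ induces the inclusion of manifolds in derived orbifolds, and $\zeta\circ\iota$ is homotopic to the identity through $E_\infty$ maps.*

In particular the retractions $d\Omega^U_*(X)\to MU_*(X)$ preserve products. As far as we know, even this consequence is new. Problem 2 is solved in Theorem 5.2 and Corollary 5.3.

We follow Joyce's principle of not perturbing. Derived *manifolds* already represent classes in $MU$, so only the stabilizers need to be removed. Consider a chart given by a finite group $G$ and an equivariant polynomial map $s:V\to W$. A $G$-*cluster* is a finite $G$-scheme $C$ whose ring of functions is the regular representation. We replace $V/G$ by a space $\tilde V$ of clusters in $V$, we replace $W$ by the bundle with fibre $\mathrm{Map}^G(C,W)$, and we replace $s$ by $C\mapsto s|_C$.

The singularities of the space of clusters in $V$ come from the stack of abstract clusters, which involves none of $V,W,s$. So we resolve that stack, once for each $G$. Compatibility with coordinate changes is then automatic. Compatibility with products can be arranged because any two product decompositions of a connected cluster have a common refinement.

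Abouzaid and Bai ask their question for a homotopical model of the spectrum, related to Pardon's constructions, which they do not specify. We construct such a model here. We do not compare it with the $A_\infty$ model built from flow categories in [ABl]. For derived manifolds, a coherent multiplicative Pontryagin–Thom theorem is proved by Blakey and Keenan [BK].

Section 2 resolves the stacks of clusters. Section 3 defines $D$ and states two comparison results, Theorems 3.8 and 3.9, whose proofs are deferred to Appendices A and B. Section 4 proves Theorem A, and §5 treats algebraic geometry.

## 2 Clusters and their resolutions

Schemes and stacks are over $\mathbb C$, and groups $G,H,\ldots$ are finite.

### 2.1 The stack of $G$-clusters

Clusters in a representation were introduced by Ito and Nakamura [IN]. The stack of abstract clusters and its main component were studied by Tonini [T].

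**Definition 2.1.** A *family of $G$-clusters* over $S$ is a finite locally free $C\to S$ with a fibrewise $G$-action, such that the functions on each geometric fibre form the regular representation.

These families form an algebraic stack $\mathcal C_G=[C_G/\Gamma_G]$. Here $C_G$ is the affine scheme of invariant commutative unital algebra structures on the representation $\mathbb C[G]$, and $\Gamma_G$ is the connected group of automorphisms of this representation. The reduced clusters are the free orbits, and they form an open substack $BG$. Write $\mathcal Z_G=[Z_G/\Gamma_G]$ for its reduced closure. Then $Z_G$ is an irreducible variety on which $\Gamma_G\rtimes\mathrm{Aut}(G)$ acts.

A cluster has only constant invariant functions, so $G$ permutes its connected components transitively.

**Lemma 2.2.** **(a)** *For an injective homomorphism $H\to G$, induction $C\mapsto G\times_HC$ is a representable étale map $\mathcal Z_H\to\mathcal Z_G$. It identifies $\mathcal Z_H$ with the stack of pairs consisting of $C$ in $\mathcal Z_G$ and a $G$-map $C\to G/H$.*

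**(b)** *Taking products defines an open immersion $\mathcal Z_{G_1}\times\mathcal Z_{G_2}\to\mathcal Z_{G_1\times G_2}$.*

*Proof.* Equivariant maps $C\to G/H$ are given by idempotents, so they are represented by a scheme étale over the base. The fibre of $C$ over the identity coset is an $H$-scheme whose functions have locally constant character. Thus $\mathcal C_H$ is open and closed in the stack of pairs, and $\mathcal C_H\to\mathcal C_G$ is étale. The preimage of $BG$ is $BH$. Closures commute with étale pullback, so the preimage of $\mathcal Z_G$ is $\mathcal Z_H$. Over $\mathcal Z_G$, free orbits are dense in the stack of pairs, so the character above is always the regular one. This proves (a).

The product map identifies $\mathcal C_{G_1}\times\mathcal C_{G_2}$ with the open substack on which $C\to C/G_2\times C/G_1$ is an isomorphism. Taking closures of the free orbits gives (b). $\square$

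In particular, a connected component of a cluster in $\mathcal Z_G$ is a cluster for its stabilizer.

### 2.2 Resolutions compatible with induction and products

**Theorem 2.3.** *There are blow-ups $\mathcal R_G\to\mathcal Z_G$, for all finite groups $G$, which are isomorphisms over $BG$, such that each $\mathcal R_G$ is smooth and:*

**(i)** *the pullback of $\mathcal R_G$ to $\mathcal Z_H$ is $\mathcal R_H$, for every injective $H\to G$;*

**(ii)** *the restriction of $\mathcal R_{G_1\times G_2}$ to $\mathcal Z_{G_1}\times\mathcal Z_{G_2}$ is $\mathcal R_{G_1}\times\mathcal R_{G_2}$.*

The isomorphisms in (i) and (ii) extend the identity on a dense open substack, so they are unique and satisfy all coherence conditions.

*Proof.* Write $I\boxtimes J$ for the product of the pullbacks of two ideals to a product. We show by induction on $n$ that there are ideals $I_G$ on $\mathcal Z_G$ for $|G|\le n$, trivial on $BG$ and with smooth blow-ups, such that $I_G$ pulls back to $I_H$ in (i), and $I_{G_1\times G_2}$ restricts to $I_{G_1}\boxtimes I_{G_2}$ in (ii). The inductive step replaces all earlier ideals by a common power, which does not change their blow-ups. For $n=1$ take the unit ideal.

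Let $|G|=n>1$. We have two kinds of étale map to $\mathcal Z_G$ whose sources already carry an ideal:

- $\mathcal Z_H$ with $I_H$, for proper subgroups $H\subset G$;
- $\mathcal Z_{G_1}\times\mathcal Z_{G_2}$ with $I_{G_1}\boxtimes I_{G_2}$, for decompositions $G=G_1\times G_2$ into nontrivial subgroups.

Steps 1–3 show that these ideals agree on overlaps.

**Step 1: two subgroups.** Decomposing $G/H\times G/H'$ into orbits and using Lemma 2.2(a), we see that $\mathcal Z_H\times_{\mathcal Z_G}\mathcal Z_{H'}$ is a disjoint union of stacks $\mathcal Z_{H\cap gH'g^{-1}}$, with both projections given by induction. So both ideals pull back to $I_{H\cap gH'g^{-1}}$.

**Step 2: a subgroup and a decomposition.** A point of the overlap is a cluster $C_1\times C_2$ with a map to $G/H$. Choose components $C_j'\subset C_j$ such that $C_1'\times C_2'$ maps to the identity coset, and let $H_j\subset G_j$ be their stabilizers. Then $H_1\times H_2\subset H$, and $\mathcal Z_{H_1}\times\mathcal Z_{H_2}$ is an étale neighbourhood of the point in the overlap. Both ideals pull back to $I_{H_1}\boxtimes I_{H_2}$.

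**Step 3: two decompositions.** Let $C=\operatorname{Spec}A$ be a product for both $G=G_1\times G_2$ and $G=G_1'\times G_2'$. If $C$ is disconnected then it is induced from a proper subgroup, and Step 2 shows that the ideals agree near $C$.

Otherwise $A$ is local. Let $\Theta$ be its cotangent space. Since $A=A_1\otimes A_2$, we have $\Theta=\Theta_1\oplus\Theta_2$. Each $\Theta_j$ has no $G_j$-invariants, as $A_j^{G_j}=\mathbb C$. It is a faithful representation of $G_j$, as the regular representation $A_j$ is a quotient of $\operatorname{Sym}\Theta_j$. Hence $\Theta_1=\Theta^{G_2}$ and $\Theta_2=\Theta^{G_1}$, and $G_1$ is exactly the subgroup acting trivially on $\Theta_2$. The same holds for $\Theta=\Theta_1'\oplus\Theta_2'$. All four subspaces are sums of isotypic components, so
$$\Theta=\bigoplus_{i,j}\Theta_i\cap\Theta_j'.$$

Write $g\in G_1$ as $g_1'g_2'$ with $g_j'\in G_j'$. Then $g_1'$ acts as $g$ on $\Theta_1'$ and trivially on $\Theta_2'$. So it acts trivially on $\Theta_2$, and lies in $G_1$. Putting $G_{ij}=G_i\cap G_j'$, we obtain by symmetry $G_i=G_{i1}\times G_{i2}$ and $G_j'=G_{1j}\times G_{2j}$.

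Taking $G_2$-invariants in $A=A_1'\otimes A_2'$ shows that $A_1$ is a tensor product for $G_{11}\times G_{12}$, and similarly for $A_2$. Thus $C$ lies in the open substack $\prod_{i,j}\mathcal Z_{G_{ij}}$, on which both ideals equal $\boxtimes_{i,j}I_{G_{ij}}$.

**Step 4: extension.** By étale descent we obtain an ideal $I_U$ on an open set $U\subset Z_G$ containing the free orbits. Its blow-up is smooth. Both $U$ and $I_U$ are invariant under $\Gamma_G\rtimes\mathrm{Aut}(G)$, and hence so is the ideal $I$ of the schematic closure of the subscheme defined by $I_U$.

By canonical resolution of singularities [BM], $\mathrm{Bl}_IZ_G$ is resolved by a sequence of blow-ups in invariant centres lying over its singular locus, and so over $Z_G\setminus U$. Now if $p$ is the blow-up of an ideal $I$, and $J$ is an ideal on its source, then for large $N$ the composite of $p$ with the blow-up of $J$ is the blow-up of $I\cdot p_*(I^NJ)$. Applying this repeatedly, our resolution is the blow-up of an invariant ideal $I_G$ whose restriction to $U$ is a power of $I_U$.

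Do this for one group in each isomorphism class of order $n$. Invariance under $\mathrm{Aut}(G)$ lets us transport the result to the others. There are finitely many classes, so after taking powers we have $I_G|_U=I_U^N$ with a single $N$. Replacing the earlier ideals by their $N$th powers completes the induction. $\square$

We fix one such system $(\mathcal R_G)$ for the rest of the paper.

### 2.3 Resolving linear orbifolds

**Definition 2.4.** For a complex representation $W$ of $G$, let $\tilde W$ be the vector bundle on $\mathcal R_G$ with fibre $\mathrm{Map}^G(C,W)=(\mathcal O(C)\otimes W)^G$. Its rank is $\dim W$.

For a faithful representation $V$, let $\tilde V_G$ be the open substack of the total space of this bundle, for $W=V$, on which $C\to V$ is a closed embedding. We also write $\tilde W$ for the pullback of $\tilde W$ to $\tilde V_G$. The support of an embedded cluster is one orbit, which defines $\pi:\tilde V_G\to V/G$.

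**Proposition 2.5.** **(a)** *$\tilde V_G$ is a smooth irreducible variety and $\pi$ is projective. Over the dense open set of free orbits, $\pi$ is an isomorphism and identifies $\tilde W$ with $(V\times W)/G$.*

**(b)** *Let $H\subset G$, and let $N\subset V$ be an $H$-invariant analytic open set with $G\times_HN\to V$ injective. Then induction identifies $\pi^{-1}(N/H)\subset\tilde V_H$ with $\pi^{-1}(GN/G)\subset\tilde V_G$, together with the bundles $\tilde W$.*

**(c)** *For faithful representations $V_j$ of $G_j$, taking products identifies $(\tilde V_1)_{G_1}\times(\tilde V_2)_{G_2}$ with $(V_1\oplus V_2)^\sim_{G_1\times G_2}$, and $\tilde W_1\oplus\tilde W_2$ with $(W_1\oplus W_2)^\sim$.*

**(d)** *For any representation $F$, the clusters which project isomorphically to their images in $V$ form an open subset of $(V\oplus F)^\sim_G$. It is the total space of $\tilde F\to\tilde V_G$.*

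*Proof.* As $\tilde V_G$ is open in a vector bundle over $\mathcal R_G$, it is smooth and irreducible. It equals $G\text{-Hilb}(V)\times_{\mathcal C_G}\mathcal R_G$, and the $G$-Hilbert scheme is projective over $V/G$. A cluster supported on a free orbit equals that orbit. This gives (a).

A cluster in $GN$ has a canonical map to $G/H$, so (b) follows from Lemma 2.2(a) and Theorem 2.3(i).

For (c), suppose $\mathbb C[V_1]\otimes\mathbb C[V_2]\to A$ is surjective. It factors through $A^{G_2}\otimes A^{G_1}\to A$, which is therefore surjective, and so bijective by counting ranks. Hence the cluster is a product of clusters embedded in $V_1$ and $V_2$. The same holds in families, and we apply Theorem 2.3(ii).

The clusters in (d) are the graphs of equivariant maps $C\to F$ with $C\subset V$. $\square$

## 3 The Kuranishi bordism spectrum

### 3.1 Bordism groups, and conventions

Orbifolds are Hausdorff and second countable, and $X$ denotes a finite CW complex. The results extend to all CW complexes by direct limits.

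**Definition 3.1** ([P2, §1.2], [AB, §1.3]). A *derived orbifold over $X$* is a quadruple $(U,F,s,f)$, where $U$ is an orbifold, $F\to U$ a real vector bundle, $s$ a section with compact zero set, and $f:U\to X$ a continuous map.

A *stable complex structure* is a real bundle $F'$ with complex structures on $TU\oplus F'\oplus\mathbb R^a$ and $F\oplus F'$. It is taken up to homotopy, adding complex bundles to $F'$, and adding $\mathbb C$ to $\mathbb R^a$.

The group $d\Omega^U_k(X)$ consists of stably complex derived orbifolds with $\dim U-\operatorname{rank}F=k$, modulo bordism, restriction to a neighbourhood of $s^{-1}(0)$, and *stabilization*. Stabilization by a bundle $F''$ replaces $U$ by its total space, $F$ by $F\oplus F''$, and $s$ by its sum with the tautological section. In [AB] this group is written $d\Omega^U_k(R(X))$.

We describe spaces by sheaves of sets $\mathcal F$ on the category of smooth manifolds, as in Madsen and Weiss [MW, §2.4]. The homotopy type of $\mathcal F$ is that of the simplicial set of its values on extended simplices. Homotopy classes of maps from a manifold $P$ are then concordance classes in $\mathcal F(P)$. We use their *surjectivity criterion*: a map $\mathcal F\to\mathcal G$ is an equivalence if every element of $\mathcal G(P)$, lifted to $\mathcal F$ near a closed set $A\subset P$, is concordant relative to $A$ to one for which the lift extends over $P$.

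Colimits and Kan extensions are homotopical. The colimit of a lax symmetric monoidal functor to spectra is an $E_\infty$ ring, naturally in symmetric monoidal functors and monoidal transformations [L2, §3.1.3], [ACB, §2].

A *cosheaf* on a space is a functor from its open sets to spectra which sends $\emptyset$ to zero, unions of two sets to pushouts, and directed unions to colimits.

**Principle 3.2.** *A map of cosheaves on the underlying space of an orbifold is an equivalence if it is so on a basis of open sets.*

Indeed, a cosheaf extends to a colimit-preserving functor on the $\infty$-topos of sheaves. All open sets are paracompact of finite covering dimension, so this $\infty$-topos is hypercomplete [L1, 7.2.1.12, 7.2.3.6], and is generated under colimits by any basis.

### 3.2 Charts and coordinate changes

We modify the coordinate changes of [FO1] and [J, §2.3] in two ways. We omit the sections, and we add enough data for sections to push forward functorially.

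**Definition 3.3.** A *chart* is a pair $K=(Y,E)$, where $Y$ is an effective almost complex orbifold with stabilizers of bounded order, and $E\to Y$ is a complex vector bundle of rank $\dim_{\mathbb C}Y$. An *embedding* of orbifolds is a homeomorphism onto its image which is smoothly modelled on $[V/G]\subset[(V\oplus F)/G]$.

A *linear change* $(V,W)\to(V',W')$ between pairs of real vector spaces consists of linear maps
$$\alpha:V\to V',\qquad\rho:V'\to V,\qquad\phi:W\to W',\qquad\sigma:V'\to W'$$
such that $\rho\alpha=1$, $\sigma\alpha=0$, and $\phi+\sigma:W\oplus\ker\rho\to W'$ is an isomorphism. The composite of two linear changes is $(\alpha'\alpha,\ \rho\rho',\ \phi'\phi,\ \phi'\sigma\rho'+\sigma')$.

A *coordinate change* $(Y,E)\to(Y',E')$ consists of:

- an embedding $i:Y\to Y'$;
- germs along $i(Y)$ of a smooth map $r:Y'\to Y$ with $ri=\mathrm{id}$, a real bundle map $\phi:r^*E\to E'$, and a smooth section $\tau$ of $E'$ vanishing on $i(Y)$;
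- a smooth path $(\alpha_u,\rho_u,\phi_u,\sigma_u)_{u\in[0,1]}$ of fibrewise linear changes $(TY,E)\to i^*(TY',E')$, equal to $(di,dr,\phi,d\tau)$ at $u=0$ and complex linear at $u=1$.

The maps $i,r$ send dense sets to points with trivial stabilizer. So they have no automorphisms, and we identify isomorphic maps. Near $i(Y)$, the section $\tau$ lies in the image of $\phi$ only on $i(Y)$.

Coordinate changes compose by $(i'i,\ rr',\ \phi'\phi,\ \phi'(r'^*\tau)+\tau')$, with paths composed pointwise in $u$, a device used by Andrade [An]. A *family* over a manifold $P$ is given by the same data for an embedding $P\times Y\to P\times Y'$ over $P$, with derivatives taken along the fibres.

This defines a category $\mathcal K$ enriched in sheaves, symmetric monoidal under Cartesian product. Let $\mathcal K_0$ be the full subcategory on which $Y$ is a manifold.

The *core* of a coordinate change is $(i,\alpha_u,\phi_u,\chi_u)$, where $\chi_u:\operatorname{coker}\alpha_u\to\operatorname{coker}\phi_u$ is induced by $\sigma_u$. In general a core means such data with $\alpha_u,\phi_u$ injective, $\chi_u$ an isomorphism, $\alpha_0=di$, and all three complex linear at $u=1$. Cores compose, compatibly with coordinate changes.

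**Lemma 3.4.** *The map from $\mathcal K(K,K')$ to the sheaf of cores is an equivalence.*

*Proof.* Given a family of cores, the possible $\rho_u,\sigma_u$ are sections of bundles of affine spaces, so they can be chosen, complex linear at $u=1$. A tubular neighbourhood with fibres tangent to $\ker\rho_0$ gives $r$. We then extend $\phi_0$ to $\phi$, and choose $\tau$ with derivative $\sigma_0$.

Two lifts of one family can be patched by a cutoff function on $P$. Interpolate $\rho_u,\sigma_u,\tau$ linearly, interpolate $r$ along short geodesics in $Y$, and interpolate $\phi$ linearly after parallel transport along these geodesics. The surjectivity criterion applies. $\square$

For a complex bundle $F\to Y$, let $K_F=(Y_F,E\oplus F)$, where $Y_F$ is the total space of $F$, made almost complex using a connection. The zero section, the projection and the tautological section define a coordinate change $\mathrm{st}_F:K\to K_F$ with constant path.

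### 3.3 The spectrum of sections of a chart

**Definition 3.5.** For $K=(Y,E)$, let $T(K;X)_n(P)$ consist of triples $(O,s,f)$, where $O\subset P\times Y$ is open, $s$ is a continuous section of $E\oplus\mathbb R^n$ over $O$ whose zero set is proper over $P$, and $f:O\to X$ is continuous. We identify a triple with its restriction to any neighbourhood of its zero set. The base point is the triple with empty zero set. Write $T(K)$ when $X$ is a point.

A coordinate change acts by
$$(O,s,f)\longmapsto\bigl(r^{-1}(O),\ (\phi\oplus1)r^*s+\tau,\ fr\bigr).\tag{1}$$
The new zero set is $i(s^{-1}(0))$. Fibre product over $P$ gives associative, commutative and unital pairings
$$T(K)_n\wedge T(K';X)_m\to T(K\times K';X)_{n+m}.$$
The function $t\mapsto t-\frac12$ on the extended $1$-simplex defines $S^1\to T(*,0)_1$, and multiplication by it makes each $T(K;X)$ a symmetric spectrum. Thus $T$ is a lax symmetric monoidal functor from $\mathcal K$ to spectra.

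**Lemma 3.6.** **(a)** *$T(K;X)_n$ is equivalent to the space of compactly supported sections of $S^{E\oplus\mathbb R^n}\wedge X_+$ over $Y$, and $\pi_kT(K;X)=\varinjlim_n\pi_{k+n}T(K;X)_n$.*

**(b)** *The functor $U\mapsto T(U,E|_U;X)$ is a cosheaf on $Y$.*

**(c)** *The natural map $T(K)\wedge X_+\to T(K;X)$ is an equivalence.*

*Proof.* A family of sections with support proper over $P$ determines a triple, by restricting to where it is not the base point. Suppose a triple $(O,s,f)$ comes from such a family over a neighbourhood of $A$. Take a cutoff $\beta$ on $P$, supported in this neighbourhood and equal to $1$ near $A$. Take also a cutoff $\mu$, equal to $1$ near $s^{-1}(0)$, with small support proper over $P$. Then $s/\max(\mu,\beta)$ extends by the base point to a lift over $P$. This gives the equivalence in (a). The action of $\Sigma_n$ extends to $O(n)$, so the spectrum is semistable, and its homotopy groups are as stated.

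The fibres are equivariant neighbourhood retracts. So restricting compactly supported sections to a closed set is a fibration, whose fibre is equivalent to the compactly supported sections on the complement. Applying this to $(U\cup U')\setminus U=U'\setminus(U\cap U')$ gives the pushout in (b). Directed unions are handled by compactness.

By Principle 3.2 it suffices to prove (c) for $Y=[V/G]$ and $E$ given by a representation $W$. The $n$th space is then $\mathrm{Map}^G_*(S^V,S^W\wedge S^n\wedge X_+)$. Now $S^V$ is a finite $G$-CW complex, and a cell $G/H\times D^j$ contributes the spectrum $\Sigma^{-j}S^{W^H}\wedge X_+$. Induction over the cells proves (c). $\square$

### 3.4 Linear charts, and the definition of $D$

**Definition 3.7.** A *linear chart* $L=(G,B,W)$ consists of a finite group $G$, a bounded convex invariant open neighbourhood $B$ of $0$ in a faithful complex representation $V$, and a complex representation $W$ with $\dim W=\dim V$. It defines a chart on $[B/G]$.

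An *affine coordinate change* $(H,B,W)\to(G,B',W')$ is a coordinate change with constant path, given by an injective homomorphism $H\to G$, a point $w\in(B')^H$, and an $H$-equivariant complex linear change $(\alpha,\rho,\phi,\sigma)$, through
$$i(v)=w+\alpha v,\qquad r(x)=\rho(x-w),\qquad\tau(x)=\sigma(x-w).$$
That $i$ is an embedding of orbifolds means that $G\times_HB\to B'$ is an embedding. Families are required to have this form locally on $P$.

These changes are closed under composition and products. So we have a symmetric monoidal category $\mathcal L$ with a symmetric monoidal functor $\mathcal L\to\mathcal K$. Let $\mathcal L_0$ be the full subcategory with $G=1$. Define an $E_\infty$ ring spectrum by
$$D=\operatorname{colim}_{\mathcal K}T.$$

This is a multiplicative form of Pardon's exhaustion of the universal orbispace by orbifolds [P2, Example 1.1]. The next two theorems are proved in Appendices A and B.

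**Theorem 3.8.** *The maps $\operatorname{colim}_{\mathcal L}T\to\operatorname{colim}_{\mathcal K}T$ and $\operatorname{colim}_{\mathcal L_0}T\to\operatorname{colim}_{\mathcal K_0}T$ are equivalences.*

**Theorem 3.9.** *Regarding a triple $(O,s,f)$ as a derived orbifold gives a natural isomorphism $\pi_*(D\wedge X_+)\cong d\Omega^U_*(X)$, which takes the multiplication of $D$ to Cartesian product.*

**Proposition 3.10.** *As an $E_\infty$ ring, $\operatorname{colim}_{\mathcal L_0}T$ is $MU$.*

*Proof.* Temporarily drop the condition $\dim V=\dim W$. Forgetting $B$ and $w$ is an equivalence from $\mathcal L_0$ to the category of pairs $(V,W)$ and complex linear changes, by convexity and rescaling. The latter is Quillen's category $S^{-1}S$ for the groupoid $S$ of complex vector spaces. So $W\mapsto(0,W)$ exhibits its classifying space as the group completion $\mathbb Z\times BU$ [G].

By Lemma 3.6(a), $T(V,W)$ is the mapping spectrum from $S^V$ to $\Sigma^\infty S^W$. Thus $T$ is strong monoidal, has invertible values, and inverts all morphisms. It therefore defines an infinite loop map $\mathbb Z\times BU\to\mathrm{Pic}(\mathbb S)$ extending $W\mapsto\Sigma^\infty S^W$. By the universal property of group completion this is the complex $J$-homomorphism. Its colimit over $0\times BU$ is $MU$, with the standard $E_\infty$ structure [ACB]. $\square$

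Let $\iota:MU\to D$ be induced by $\mathcal L_0\to\mathcal K$. Under Theorem 3.9 it sends a class to the zero set of a representative, which may be taken transverse. So it induces the usual inclusion of manifold bordism.

## 4 The splitting

### 4.1 Resolving linear charts

For $L=(G,B,W)$ put $\tilde B=\pi^{-1}(B/G)\subset\tilde V_G$. By Proposition 2.5(a), $RL=(\tilde B,\tilde W)$ is an object of $\mathcal K_0$.

**Proposition 4.1.** *$R$ extends to an enriched symmetric monoidal functor $\mathcal L\to\mathcal K_0$, whose restriction to $\mathcal L_0$ is the natural functor.*

*Proof.* Consider an affine coordinate change $(H,B,W)\to(G,B',W')$, and put $F=\ker\rho$. Moving the origin to $w$, we identify $V'=V\oplus F$ and $W'=W\oplus F$ as $H$-representations, so that $r$ and $\tau$ are the two projections.

Since $G\times_HB\to B'$ is an embedding, $i(B)$ has an $H$-invariant neighbourhood $N$ with $G\times_HN\to B'$ injective. By Proposition 2.5(b),(d), a neighbourhood of the zero section of $\tilde F\to\tilde B$ is identified with an open subset of $\tilde B'$, on which $\tilde W'=\tilde W\oplus\tilde F$.

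The zero section, the projection, the inclusion of $\tilde W$ and the tautological section form a coordinate change $RL\to RL'$. It is holomorphic, so we give it the constant path. On clusters it is given by $C\mapsto G\cdot i(C)$, $C\mapsto r(C)$ and $C\mapsto\tau|_C$, so it varies smoothly in families.

Over the free orbits this is the original coordinate change. These orbits are dense, so $R$ preserves composition. Proposition 2.5(c) gives isomorphisms $RL\times RL'\cong R(L\times L')$, which are natural, associative and symmetric for the same reason. $\square$

### 4.2 Admissible sections

A continuous section need not lift to $\tilde B$. Those we use are a continuous version of the normally polynomial sections of Fukaya and Ono [FO2], with no genericity condition.

**Definition 4.2.** Regard $(O,s)\in T(L)_n(P)$ as an equivariant map from an invariant open subset of $P\times B$ to $W\oplus\mathbb R^n$. Call $s$ *admissible at $(p,x)$* if near this point its $W$-component is a finite sum
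$$\textstyle\sum_jh_jq_j,\tag{2}$$
where the $h_j$ are continuous complex functions invariant under the stabilizer $G_x$, and the $q_j:V\to W$ are $G_x$-equivariant complex polynomial maps. This is an open condition on $(p,x)$. Let $T^{\rm ad}(L)\subset T(L)$ consist of the germs which are admissible along their zero sets.

Admissibility is preserved by products. It is also preserved by (1) for affine coordinate changes, as $r$ and $\tau$ are equivariant complex affine maps. So $T^{\rm ad}$ is a lax symmetric monoidal subfunctor of $T|_{\mathcal L}$. It equals $T$ on $\mathcal L_0$.

**Proposition 4.3.** *The inclusion $T^{\rm ad}(L)\to T(L)$ is an equivalence.*

*Proof.* We apply the surjectivity criterion in each level. After shrinking $O$, we may suppose that $s$ is admissible at all points over a neighbourhood $A'$ of $A$. Choose a closed neighbourhood $Z$ of $s^{-1}(0)$ in $O$ which is proper over $P$. Choose also a positive invariant continuous function $\epsilon$ on $O$ with $\epsilon\le|s|$ outside $Z$.

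Near any point $(p,x)$, the constant $s(p,x)$ is a $G_x$-equivariant polynomial approximating $s$ to within $\epsilon$. Extend it equivariantly to a neighbourhood of the orbit. Patching with an invariant partition of unity gives an admissible $s_1$ with $|s_1-s|<\epsilon$.

Let $\beta:P\to[0,1]$ be supported in $A'$ and equal to $1$ near $A$. The sections $s+t(1-\beta)(s_1-s)$, for $t\in[0,1]$, vanish only in $Z$. They give a concordance relative to $A$ from $s$ to the admissible section $\beta s+(1-\beta)s_1$. $\square$

**Proposition 4.4.** *There is a monoidal natural transformation $T^{\rm ad}\to T\circ R$, equal to the identity on $\mathcal L_0$.*

*Proof.* Let $s$ be admissible on $O$, and let $\tilde O\subset P\times\tilde B$ be the preimage of $O$. Near the orbit of $x$, use Proposition 2.5(b) to regard points of $\tilde B$ as $G_x$-clusters $C$. In the notation of (2), define
$$\tilde s(p,C)=\textstyle\sum_jh_j(p,\pi(C))\;q_j|_C\ \in\ \mathrm{Map}^{G_x}(C,W).$$
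The $\mathbb R^n$-component of $s$ is invariant, and we pull it back by $\pi$. These local sections are continuous, and agree with $s$ on the dense set of free orbits. So they are independent of (2), and glue to a section $\tilde s$ over $\tilde O$.

If $\tilde s(p,C)=0$, evaluating at a closed point $x$ of $C$ gives $s(p,x)=0$. As $\pi$ is proper, $\tilde s^{-1}(0)$ is proper over $P$, and the germ of $\tilde s$ depends only on that of $s$. Thus $s\mapsto\tilde s$ maps $T^{\rm ad}(L)$ to $T(RL)$. By density it preserves products, and hence the structure maps of the spectra.

For naturality, let $s'$ be the image of $s$ under (1), and use the notation of Proposition 4.1. By density, the lift of $s'$ agrees near $\tilde B\subset\tilde B'$ with the image of $\tilde s$. We must check that it has no other zeros. The $F$-component of $s'$ is the projection $V\oplus F\to F$. So if the lift vanishes at an $H$-cluster $C$, this projection vanishes on the scheme $C$. Hence $C\subset V$, and the point lies in $\tilde B$. The two germs are therefore equal. $\square$

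### 4.3 Proof of Theorem A

Theorem 3.8 and Propositions 3.10, 4.1, 4.3 and 4.4 give maps of $E_\infty$ rings
$$D\xleftarrow{\ \simeq\ }\operatorname{colim}_{\mathcal L}T^{\rm ad}\longrightarrow\operatorname{colim}_{\mathcal K_0}T\xleftarrow{\ \simeq\ }\operatorname{colim}_{\mathcal L_0}T=MU.$$
Inverting the equivalences defines $\zeta:D\to MU$. On $\mathcal L_0$, the functor $R$ is the natural one and both transformations are identities. So this is a diagram of $E_\infty$ rings under $\operatorname{colim}_{\mathcal L_0}T$, and $\zeta\circ\iota\simeq\mathrm{id}$. Theorem 3.9 identifies the theory that $D$ represents. $\square$

**Example 4.5.** Let $G=\mathbb Z_2$ act by $-1$ on $V=W=\mathbb C$. The stack $\mathcal Z_G$ is already smooth, so we may take $\mathcal R_G=\mathcal Z_G$. The clusters in $V$ are $\{z^2=t\}$ for $t\in\mathbb C$, and $\tilde W$ is trivialized by the function $z$.

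The section $s=z^{2k+1}$ has rational count $k+\frac12$. Its lift is $\tilde s=t^k$, so $\zeta$ sends its class to $k\in\pi_0MU$. When $k=0$, this class is that of $[*/\mathbb Z_2]$.

## 5 Applications in algebraic geometry

### 5.1 Clusters without a chosen group

Let $\mathcal Z(S)$ consist of the stacks $\mathcal P\to S$ which are, étale locally on $S$, of the form $[C/G]$ for some $G$ and some $C$ in $\mathcal Z_G$. Each component of such a cluster is acted on faithfully by its stabilizer. So equivalences between these stacks have no nontrivial automorphisms, and $\mathcal Z$ is a stack in groupoids.

**Lemma 5.1.** *The stack $\mathcal Z$ is algebraic, and the $\mathcal Z_G$ form an étale cover of it. A lift of $\mathcal P$ to $\mathcal Z_G$ is the same as a representable map $\mathcal P\to BG$. The $\mathcal R_G$ descend to a smooth stack $\mathcal R\to\mathcal Z$, which is a blow-up over each quasi-compact open substack.*

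*Proof.* Over a strictly henselian base, $\mathcal P=[C_0/H]$ with $C_0$ local, by Lemma 2.2(a). So $G$-torsors on $\mathcal P$ come from homomorphisms $H\to G$. The total space is a scheme exactly when the homomorphism is injective, and it is then $G\times_HC_0$. This gives the description of lifts.

It follows that $\mathcal Z_G\times_{\mathcal Z}\mathcal Z_{G'}$ is the open substack of $\mathcal Z_{G\times G'}$ on which $G$ and $G'$ each act freely. It has an étale cover by the $\mathcal Z_H$, for subgroups $H\subset G\times G'$ injecting into both factors, and on these the two projections are induction maps. So the projections are étale, and the schemes $Z_G$ form a smooth atlas of $\mathcal Z$. Also, the ideals $I_G$ for $|G|\le n$ in the proof of Theorem 2.3 descend, for each $n$. $\square$

### 5.2 Virtual classes in algebraic cobordism

Write $\Omega_*$ for the algebraic cobordism of Levine and Morel [LM]. Lowrey and Schürg [LS] construct pullbacks in $\Omega_*$ along quasi-smooth maps of quasi-projective derived schemes. These are compatible with composition, with external products, and with proper pushforward in homotopy Cartesian squares. Pulling back $1$ from a point gives every quasi-smooth quasi-projective derived scheme a *virtual class* in the cobordism of its truncation.

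Call a quasi-smooth derived Deligne–Mumford stack *good* if its truncation is a separated global quotient of finite type with quasi-projective coarse space.

**Theorem 5.2.** *To each good stack $\mathcal M$ of virtual dimension $d$, with coarse space $M$, one can associate a quasi-smooth derived scheme $\widetilde{\mathcal M}$ of virtual dimension $d$, whose truncation is projective over $M$, such that:*

**(a)** *$\widetilde{\mathcal M}=\mathcal M$ over the open set where stabilizers are trivial;*

**(b)** *$(\mathcal M_1\times\mathcal M_2)^\sim\simeq\widetilde{\mathcal M}_1\times\widetilde{\mathcal M}_2$;*

**(c)** *$(\mathcal M\times_NN')^\sim\simeq\widetilde{\mathcal M}\times_NN'$ for maps $\mathcal M\to N\leftarrow N'$, where $N,N'$ are smooth quasi-projective varieties and fibre products are derived.*

*Pushing forward the virtual class of $\widetilde{\mathcal M}$ gives an integral class $[\mathcal M]^\Omega\in\Omega_d(M)$. It is multiplicative, and it is the usual virtual class when $\mathcal M$ is a derived scheme.*

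*Proof.* Let $\mathcal P\to\mathcal R$ be the universal family. Define a map from a derived scheme $S$ to $\widetilde{\mathcal M}$ to be a map $S\to\mathcal R$ together with a closed embedding $\mathcal P_S\to\mathcal M\times S$ over $S$. The coarse space of $\mathcal P_S$ is $S$, so the truncation of $\widetilde{\mathcal M}$ maps to $M$.

Étale locally on $M$ we have $\mathcal M=[U/G]$, where $U$ is the derived zero scheme of an equivariant polynomial map $s:V\to W$. Stabilizing, we may take $V$ faithful. By Lemma 5.1, an $S$-point of $\widetilde{\mathcal M}$ is then a map $S\to\mathcal R_G$ with an equivariant embedding of its cluster in $U$. The functor $\mathrm{Map}^G(C,-)$ preserves derived fibre products. So $\widetilde{\mathcal M}$ is locally the derived zero scheme of the section $C\mapsto s|_C$ of $\tilde W\to\tilde V_G$.

By Proposition 2.5(a), $\widetilde{\mathcal M}$ is therefore a quasi-smooth derived algebraic space of virtual dimension $\dim V-\dim W=d$, with truncation proper over $M$, and (a) holds.

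The substacks of the truncation of $\mathcal M$ which belong to $\mathcal Z$ form a closed, quasi-compact subspace of its Hilbert functor, as we see in the same local charts. The components of this Hilbert functor are quasi-projective, by Olsson and Starr [OS, Theorem 1.5]. The truncation of $\widetilde{\mathcal M}$ is the pullback of $\mathcal R\to\mathcal Z$ to this subspace. So it is quasi-projective, and hence projective over $M$.

By Theorem 2.3(ii), $(\mathcal P_1,\mathcal P_2)\mapsto\mathcal P_1\times_S\mathcal P_2$ lifts to a map $\mathcal R\times\mathcal R\to\mathcal R$. This defines the map in (b), which is an equivalence in local charts by Proposition 2.5(c).

For (c), the invariant functions on a family of clusters are the functions on its base. So every map from $\mathcal P_S$ to a scheme factors uniquely through $S$. An embedding in $\mathcal M\times_NN'$ is thus an embedding in $\mathcal M$ together with a lift of $S\to N$ to $N'$. $\square$

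Chen and Tseng [CT] used the Olsson–Starr functor in a similar way to glue $G$-Hilbert schemes over a smooth stack.

For a smooth projective variety $X$, the stack of stable maps $\overline{\mathcal M}_{g,m}(X,\beta)$ has a quasi-smooth derived structure [STV], and is good [AGOT]. We deduce:

**Corollary 5.3.** *Pushing forward $[\overline{\mathcal M}_{g,m}(X,\beta)]^\Omega$ defines integral Gromov–Witten classes*
$$GW^\Omega_{g,m}(X,\beta)\in\Omega_d(X^m\times\overline M_{g,m}),\qquad d=c_1(X)\cdot\beta+(\dim X-3)(1-g)+m,$$
*where the coarse space $\overline M_{g,m}$ is omitted if $2g+m<3$. When the moduli stack is a smooth variety of dimension $d$, this is its cobordism class. In a smooth projective family over a smooth quasi-projective base, with $\beta$ monodromy invariant, the classes of the fibres are the Gysin restrictions of a single class.*

The last part is Theorem 5.2(c) for the relative stack of stable maps, with $N'$ a point.

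**Remark 5.4.** **(a)** Both $\zeta$ and $GW^\Omega$ depend on the system $(\mathcal R_G)$ fixed in §2.2, and on no other choice.

**(b)** We do not claim that they agree with the constructions of [AB], which use different resolutions. Nor do we compare $GW^\Omega$ with the image under $\zeta$ of a symplectic Kuranishi chart.

## A Proof that linear charts suffice

We prove Theorem 3.8. The argument follows the reduction to discs in factorization homology [AF].

### A.1 Frames

Let $L=(H,B,W)$ be a linear chart and $K=(Y,E)$ a chart. An *$L$-frame* in $K$ consists of a point $y\in Y$, an isomorphism of $H$ with its stabilizer, and equivariant complex linear maps
$$\alpha:V\hookrightarrow T_yY,\qquad\phi:W\hookrightarrow E_y,\qquad\chi:\operatorname{coker}\alpha\xrightarrow{\ \cong\ }\operatorname{coker}\phi.$$
As $V$ is faithful, frames have no automorphisms, and they form a manifold $\mathrm{Fr}_L(K)$ mapping to $Y$. Evaluating the core at $0\in B$ and $u=1$ gives a map $\mathcal K(L,K)\to\mathrm{Fr}_L(K)$.

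**Lemma A.1.** *This map is an equivalence. If $L'$ is a linear chart, so is $\mathcal L(L,L')\to\mathrm{Fr}_L(L')$. Hence $\mathcal L\to\mathcal K$ is fully faithful as a functor of $\infty$-categories.*

*Proof.* By Lemma 3.4 we may work with cores.

First, embeddings $i:[B/H]\to Y$ are equivalent to their $1$-jets at $0$, by the usual argument for discs. Given a family over $P$, precompose with $v\mapsto\epsilon v$ for a small function $\epsilon:P\to(0,1]$, so that the image lies in an exponential chart centred at $i(0)$. In that chart, $t^{-1}i(tv)$ deforms the embedding equivariantly to its derivative. Conversely, the exponential map realizes any family of jets after rescaling.

For a fixed family of embeddings, the rest of a core is a section of a fibre bundle over $[B/H]\times[0,1]$, constrained to subbundles at $u=0,1$. Such sections can be carried along a concordance of embeddings using connections, and so can their restrictions to $0\in B$. Since $B$ contracts equivariantly to $0$, this restriction is an equivalence. Thus cores are equivalent to paths of real frames at a point which end in a complex frame. Contracting each path to its end proves the first claim.

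An affine coordinate change is determined by its frame and by $(\rho,\sigma)$, which range over an affine space. As $B$ is bounded, every family of frames in $L'$ comes from affine coordinate changes once $\alpha$ is multiplied by a sufficiently small function $\epsilon$. Families which already do so continue to do so for any $\epsilon\le1$. So we can take $\epsilon=1$ near $A$, and the surjectivity criterion applies. $\square$

### A.2 Proof of Theorem 3.8

Let $T'$ be the left Kan extension of $T|_{\mathcal L}$ to $\mathcal K$, so that
$$T'(K)=\int^{L\in\mathcal L}\mathcal K(L,K)_+\wedge T(L),\qquad\operatorname{colim}_{\mathcal K}T'=\operatorname{colim}_{\mathcal L}T.$$
It is enough to show that $T'(K)\to T(K)$ is an equivalence for each $K=(Y,E)$.

For open $U\subset Y$, the manifold $\mathrm{Fr}_L(U,E|_U)$ is the preimage of $U$ in $\mathrm{Fr}_L(K)$. So it takes unions to homotopy pushouts and directed unions to homotopy colimits. By Lemma A.1, $U\mapsto T'(U,E|_U)$ is a cosheaf. The same holds for $T$, by Lemma 3.6(b).

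Let $U$ be a small geodesic ball about $y$. The exponential map and a trivialization of $E$ are complex linear at $y$, and contracting the ball deforms their linearizations to complex linear ones. So $(U,E|_U)$ is isomorphic in $\mathcal K$ to a linear chart. On such charts $T'\to T$ is an equivalence, because $\mathcal L\to\mathcal K$ is fully faithful. These balls form a basis, so Principle 3.2 finishes the proof. The argument for $\mathcal L_0\to\mathcal K_0$ is identical. $\square$

## B Proof that $\pi_*(D\wedge X_+)\cong d\Omega^U_*(X)$

We prove Theorem 3.9 in three steps. We show that $\mathcal K$ is filtered, put derived orbifolds in a normal form, and then construct mutually inverse maps.

We use Pardon's theorem on enough vector bundles [P1, Theorem 1.1, Corollary 1.4]. It applies to separated orbispaces with stabilizers of bounded order and paracompact, finite-dimensional coarse space. These carry faithful complex vector bundles. For a representable map between two of them, every bundle of bounded rank on the source embeds in the pullback of such a bundle on the target.

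### B.1 Step 1: $\mathcal K$ is filtered

Call a coordinate change *open* if its source and target have the same dimension.

**Lemma B.1.** *Consider a family of coordinate changes $K\to K'$ over $P$ whose normal bundle $\nu=\operatorname{coker}\alpha_1$ is the pullback to $P\times Y$ of a complex bundle $F\to Y$. Then it is concordant to $g\circ\mathrm{st}_F$, for a family $g$ of open coordinate changes.*

*Proof.* Choose a smooth path of isomorphisms $\kappa_u:F\to\ker\rho_u$, complex linear at $u=1$. Take a tubular neighbourhood $P\times Y_F\to P\times Y'$ with derivative $\alpha_0+\kappa_0$ along the zero section. On the zero section we have paths of isomorphisms
$$\alpha_u+\kappa_u:TY\oplus F\to i^*TY',\qquad\phi_u+\sigma_u\kappa_u:E\oplus F\to i^*E'.$$
As $Y_F$ deformation retracts to $Y$, they extend over $P\times Y_F$ with the required conditions at $u=0,1$. This defines $g$. Now $g\circ\mathrm{st}_F$ has the given core, so Lemma 3.4 applies. $\square$

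**Proposition B.2.** *The $\infty$-category $\mathcal K$ is filtered.*

*Proof.* Finitely many charts map to a common one: stabilize them to the same dimension and take their disjoint union. By [L1, 5.3.1.1, 5.3.1.13], it remains to show that a family $K\to K'$ over a sphere $S=S^n$ becomes concordant to a constant family after composing with some $K'\to K''$.

*We first make the family open.* Glue $D^{n+1}\times Y'$ to $D^{n+1}\times Y$ along $i:S\times Y\to S\times Y'$. Near the seam, topologize the result as a subspace of $S\times\mathbb R\times Y'$. Pardon's theorem gives a complex bundle on this orbispace whose restrictions to $Y'$ and $Y$ have the form
$$\xi'=TY'\oplus F_1,\qquad\xi=TY\oplus F_0.$$
By construction $i^*\xi'\cong\xi$ over $S\times Y$. Also $\nu\oplus TY\cong i^*TY'$, so
$$\nu\oplus i^*(F_1\oplus\xi')\cong\nu\oplus TY\oplus i^*F_1\oplus F_0\cong i^*\xi'\oplus F_0\cong\xi\oplus F_0.$$
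Thus, after composing with $\mathrm{st}_{F_1\oplus\xi'}$, the normal bundle is pulled back from $Y$. By Lemma B.1 it suffices to treat a family $g_t:K\to K'$, for $t\in S$, of open coordinate changes. Write $(\alpha_{t,u},\phi_{t,u})$ for its paths.

*We now attach a handle.* Give $Q=S^{n+1}$ a height function $c:Q\to[0,5]$, and write points other than the poles as $(t,c)$ with $t\in S$. Put $Q_-=\{c<2\}$ and $Q_+=\{c>1\}$. Glue $Q_+\times Y$ to $Q_-\times Y'$ over $Q_+\cap Q_-$ using $g_t$, and glue $E$ to $E'$ using $\phi_{t,0}$. We obtain an orbifold $Z$ with a bundle $E_Z$ and a submersion $Z\to Q$. It is Hausdorff, since any two points in one fibre lie in a common piece.

Choose a smooth function $\lambda(c)$, equal to $0$ for $c\le3$ and to $1$ for $c\ge4$. Over $Q_-$, give the vertical tangent bundle and $E_Z$ the complex structures of $K'$. Over $Q_+$, give them the pullbacks of these by $\alpha_{t,\lambda(c)}$ and $\phi_{t,\lambda(c)}$. The definitions agree on the overlap. For $c\ge4$ they give the structures of $K$, so they extend over the pole.

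Identify $Q\times\mathbb R^j$ with an open subset of $\mathbb C^m$, for suitable $j,m$. After choosing a horizontal distribution, we have a chart $K''=(Z\times\mathbb R^j,\ E_Z\oplus\mathbb C^m)$.

The inclusions of the fibres over $(q,0)$ define cores $e_q:K'\to K''$ for $q\in Q_-$, and $h_q:K\to K''$ for $q\in Q_+$. In both, $\chi$ is the identity of $\mathbb C^m$. The paths of $e_q$ are constant. Those of $h_q$ are
$$u\longmapsto\alpha_{t,\lambda}^{-1}\,\alpha_{t,\lambda+u(1-\lambda)},\qquad\lambda=\lambda(c),$$
and likewise for $\phi$. Then $e_{(t,3/2)}\circ g_t=h_{(t,3/2)}$.

Moving $q$ to the pole $q_-$ of $Q_-$ on the left, and to the pole of $Q_+$ on the right, gives a concordance of cores from $e_{q_-}\circ g_t$ to a constant family. Lemma 3.4 completes the proof. $\square$

By Lemma 3.6(c) and Proposition B.2,
$$\pi_k(D\wedge X_+)=\varinjlim\nolimits_K\pi_kT(K;X).\tag{3}$$

### B.2 Step 2: normal forms

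A *normal form* is $(Y,E_0,n,s,f)$, where $Y$ is an effective almost complex orbifold with stabilizers of bounded order, $E_0$ is a complex bundle, $s$ is a section of $E_0\oplus\mathbb R^n$ with compact zero set, and $f:Y\to X$ is continuous. It is a stably complex derived orbifold, once we fix a convention for ordering trivial summands. By approximation, it makes no difference whether sections are smooth or continuous.

**Lemma B.3.** *$d\Omega^U_*(X)$ is the set of isomorphism classes of normal forms modulo:*

**(i)** *restriction to a neighbourhood of the zero set;*

**(ii)** *stabilization by a complex bundle;*

**(iii)** *exchanging a summand $\mathbb C$ of $E_0$ for a summand $\mathbb R^2$ of $\mathbb R^n$;*

**(iv)** *homotopies of the complex structures, and homotopies of $(s,f)$ with compact total zero set.*

*Proof.* These relations hold in $d\Omega^U_*(X)$. Conversely, given data as in Definition 3.1, restrict to a relatively compact neighbourhood of the zero set, then stabilize by $F'\oplus\mathbb R^a$ and by a faithful complex bundle. This gives a normal form.

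Changing these choices, or the presentation of the stable complex structure, alters it by (i)–(iv). Stabilizing the original data by a real bundle $F''$ stabilizes the normal form by $F''\otimes\mathbb C$.

Finally, extend a bordism by open collars, with a function $t$ whose levels $0$ and $1$ are its ends, and normalize it in the same way. The sections $(s,t-c)$ for $c\in[0,1]$ are a homotopy as in (iv), joining normal forms of the two ends. $\square$

### B.3 Step 3: the isomorphism

By Lemma 3.6(a), an element of (3) is represented by a chart $(Y,E)$ and a triple $(O,s,f)$. Here $O\subset\mathbb C^m\times Y$ is open, $s$ is a section of $E\oplus\mathbb R^n$ with compact zero set, and $2m=k+n$. Define $\Phi$ by sending it to the normal form $(O,E,n,s,f)$.

Concordant triples give bordant derived orbifolds, and double suspension is an instance of (ii) and (iii). By Lemma B.1, any coordinate change acts on homotopy groups as a stabilization followed by an open coordinate change. These give instances of (ii), and of (i) and (iv). So $\Phi$ is well defined.

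It is additive, since sums are represented by placing zero sets side by side in $\mathbb C^m$. It is natural in $X$, and it takes the pairings of Definition 3.5 to Cartesian products.

For the inverse, take a normal form and put $m=\dim_{\mathbb C}Y-\operatorname{rank}E_0$. Using (ii) and (iii) we may assume $m\ge0$, here and throughout any finite chain of relations. Let $\Psi$ send it to the class in $\pi_{2m}T(Y,\mathbb C^m\oplus E_0;X)_n$ of
$$\mathbb C^m\times Y\ni(z,y)\longmapsto(z,s(y)),$$
together with $f$.

Relations (i) and (ii) are induced by coordinate changes. So is a homotopy of complex structures, with $i$ the identity. A homotopy of $(s,f)$ gives a concordance. The two sides of (iii) differ, after double suspension, by exchanging two copies of $\mathbb R^2$ in the obstruction bundle, and this exchange is homotopic to the identity. So $\Psi$ is well defined, and $\Phi\Psi=\mathrm{id}$ by (ii).

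It remains to compare $(O,s,f)$ with $\Psi\Phi(O,s,f)$. Push both into the chart $(\mathbb C^m\times Y,\ \mathbb C^m\oplus E)$, the first by stabilization and the second by inclusion. With $z$ the parameter and $(z',y)$ the point of the chart, they become
$$(z,z',y)\mapsto(z',s(z,y))\qquad\text{and}\qquad(z,z',y)\mapsto(z,s(z',y)).$$
These, and their maps to $X$, differ by exchanging $z$ and $z'$. The exchange lies in the connected group $U(2m)$, and the zero sets remain compact along a path to the identity. Hence $\Psi\Phi=\mathrm{id}$, which proves Theorem 3.9. $\square$
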